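\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\let\epsilon\varepsilon
\DeclareMathOperator{\capa}{cap}

\begin{document}
\title{Finding maximal independent sets of hypergraphs is in NC}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a maximal independent set of a hypergraph with $n$ vertices and $m$ edges of arbitrary sizes can be found deterministically in time polynomial in $\log(n+m)$, using polynomially many processors. This answers a question of Karp and Ramachandran from 1990.
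\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $H$ be a hypergraph, that is, a family of nonempty subsets (edges) of a finite set $V$. A subset of $V$ is \textit{dependent} if it contains an edge and \textit{independent} otherwise. An independent set is \textit{maximal} if no other independent set contains it. The \textit{rank} of $H$ is the largest size of an edge. We assume that $H$ is given by the lists of its $n$ vertices and $m$ edges.

A search problem belongs to $\NC$ if a deterministic parallel machine (an EREW PRAM, say) with polynomially many processors solves it in polylogarithmic time. Karp and Wigderson \cite{KW} proved that finding a maximal independent set of a graph is in $\NC$ (see also \cite{ABI,L}), and Karp and Ramachandran \cite{KR} asked whether the same holds for hypergraphs. A randomized algorithm with running time about $\sqrt n$ was given in \cite{KUW}. Polylogarithmic time was achieved with randomization for fixed rank \cite{BL,Ke} and for linear hypergraphs \cite{LS}, and without it for rank $3$ \cite{DKK}. The closest earlier result is due to Harris \cite{H}, who found a deterministic algorithm for rank $r$ with running time $(\log n)^{2^{r+3}+O(1)}$. Improving on \cite{BGHS}, he deduced the time bound
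\begin{align*}
\exp\left(O\left(\frac{\log (mn)}{\log\log (mn)}\right)\right)
\end{align*}
for arbitrary hypergraphs.

In this paper we answer the question affirmatively. Our starting point is the construction used by R\"odl and Sales \cite{RS} for clique coverings. They obtain independent sets by sampling vertices at a density dictated by the degrees and then cleaning the sample, guided by an auxiliary hypergraph of tuples of large degree. (Sampling and cleaning, without the auxiliary hypergraph, also underlies \cite{BL,Ke,H}.) An arbitrary hypergraph satisfies no useful degree condition, so we will measure degrees with respect to suitably chosen edge weights.

It is convenient to describe the progress of an algorithm as follows. For an independent set $I$, let
\begin{align*}
H_I=\{e\setminus I:\: e\in H\},
\end{align*}
viewed as a hypergraph on the same vertex set $V$. A set $J$ is independent in $H_I$ exactly when $I\cup J$ is independent in $H$, and in that case $(H_I)_J=H_{I\cup J}$. We say that $I$ \textit{decides} a vertex $v$ if $v\in I$ or $\{v\}\in H_I$. A vertex decided by $I$ is decided by every independent superset of $I$, and $I$ is maximal if and only if it decides all vertices.

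\section{Results}\label{sec:results}

Our main result makes no assumption on the rank or on the degrees.

\begin{theorem}\label{th:main}
A maximal independent set of a hypergraph with $n$ vertices and $m$ edges can be found deterministically in time $O(\log^{49}(n+m))$ with $(n+m)^{O(1)}$ processors.
\end{theorem}

We have not tried to optimise the exponent. By taking complements and duals, Theorem~\ref{th:main} also places in $\NC$ the problems of finding an inclusion-minimal hitting set of a set system and an inclusion-minimal subcover of a cover.

Call a hypergraph \textit{$k$-small} if it has rank at most $k$, at most $2^k$ vertices and at most $2^k$ edges. A known reduction of the rank (see \cite{BGHS,H,KNPR}) derives Theorem~\ref{th:main} from the next statement, applied with $k=O(\log(n+m))$.

\begin{theorem}\label{th:half}
Let $k\geq 2$ be a power of two and let $H$ be a $k$-small hypergraph. An independent set that decides at least half of the vertices of $H$ can be found deterministically in time $O(k^{48})$ with $2^{O(k)}$ processors.
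\end{theorem}

The analyses in \cite{BL,Ke,H} aim to decrease the degrees of tuples. Their main obstacle is that accepting vertices shortens edges, which can make these degrees grow. We follow a different quantity, the \textit{capacity} of $H_I$ at a scale $d$, which never decreases when edges are shortened and never exceeds $n$. We show that, while half of the vertices are undecided, one round of sampling and cleaning adds $n/k^{O(1)}$ either to $|I|$ or to the capacity at one of $k^{O(1)}$ scales.

The method also applies in the distributed setting. In the CONGEST model on the incidence graph of $H$, every vertex and every edge of $H$ is a node, and each edge is linked to its vertices. The nodes know a bound $N\geq n+m$ and have distinct identifiers of $O(\log N)$ bits. In one round, $O(\log N)$ bits can be sent along every link, and local computation is free. Kutten, Nanongkai, Pandurangan and Robinson \cite{KNPR} left open whether polylogarithmically many rounds suffice in this model.

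\begin{theorem}\label{th:congest}
A maximal independent set of a hypergraph can be found deterministically in $(\log N)^{O(1)}$ rounds of the CONGEST model on its incidence graph.
\end{theorem}

Section \ref{sec:weights} introduces the capacity and the weights, and Section \ref{sec:cleaning} analyses one round of sampling and cleaning. We complete the proofs of Theorems \ref{th:main} and \ref{th:half} in Section \ref{sec:proofs} and prove Theorem \ref{th:congest} in Section \ref{sec:congest}.

\section{Weightings for Theorem \ref{th:half}}\label{sec:weights}

In this section and the next, $k\geq 2$ is a power of two and $G$ is a $k$-small hypergraph on a set $V$ of $n\geq 1$ vertices. Set
\begin{align*}
\theta=\frac{1}{2k},\qquad \gamma=\frac{\theta^2}{32},\qquad L=\frac{16k^2}{\gamma},\qquad \sigma=\frac{\theta^2}{16L},\qquad \rho=\frac{\sigma\theta^2}{4},\qquad \epsilon=\frac{\rho\sigma^2}{128k}.
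\end{align*}
These are all powers of two; in particular $L=2^{11}k^4$, $\sigma=2^{-17}k^{-6}$ and $\epsilon=2^{-62}k^{-21}$. The \textit{scales} are the numbers
\begin{align*}
d_i=\left(1+\frac{\gamma}{2k}\right)^i,\qquad 0\leq i\leq L.
\end{align*}
They satisfy $d_0=1$, $2^{8k}\leq d_L\leq 2^{12k}$ and $(d_i/d_{i-1})^k\leq 1+\gamma$.

All parallel algorithms below are deterministic and use $2^{O(k)}$ processors. The numbers they store are dyadic rationals with $k^{O(1)}$ bits. A sum or maximum of $2^{O(k)}$ such numbers, and a product or rounded quotient of two of them, can be computed in time $O(k)$.

For a real function $x$ on the subsets of $V$ and for $S\subseteq V$, let
\begin{align*}
\deg_x(S)=\sum_{e\supseteq S}x(e)\qquad\text{and}\qquad |x|=\sum_{e\subseteq V}x(e).
\end{align*}
We write $\deg_x(v)$ for $\deg_x(\{v\})$. Given a scale $d$, we define a positive semidefinite bilinear form and the \textit{load} of a set $e$ by
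\begin{align*}
\ip{x}{y}_d=\sum_{\emptyset\neq S\subseteq V}d^{|S|-1}\deg_x(S)\deg_y(S),\qquad \ell_x(e)=\sum_{\emptyset\neq S\subseteq e}d^{|S|-1}\deg_x(S).
\end{align*}
Changing the order of summation gives $\ip{x}{y}_d=\sum_e y(e)\ell_x(e)$.

A \textit{weighting} of $G$ is a nonnegative function supported on the dependent sets of $G$. Let
\begin{align*}
F_d(x)=2|x|-\ip{x}{x}_d\qquad\text{and}\qquad \capa_d(G)=\sup\{F_d(x):\: x\text{ is a weighting of }G\}.
\end{align*}
We call $\capa_d(G)$ the \textit{capacity} of $G$ at scale $d$. An upper bound on $\ip xx_d$ plays the role of the balancedness condition in \cite{RS}. Capacities of this kind are familiar from the weighted second moment method (see e.g. \cite{Ly}), and ours is a quadratic relative of the linear program behind Talagrand's spread measures \cite{T}.

If $J$ is independent, then every weighting of $G$ is a weighting of $G_J$, and so
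\begin{align}\label{eq:monotone}
\capa_d(G_J)\geq \capa_d(G).
\end{align}
Dependent sets are nonempty, so any weighting $x$ satisfies $\sum_v\deg_x(v)\geq |x|$. By the Cauchy--Schwarz inequality,
\begin{align}\label{eq:cs}
\ip xx_d\geq \sum_{v\in V}\deg_x(v)^2\geq \frac{|x|^2}{n},\qquad\text{and hence}\qquad 0\leq \capa_d(G)\leq n.
\end{align}

We say that a weighting $x$ is \textit{$d$-stable} if it is supported on the edges of $G$ and
\begin{enumerate}
\item[(a)] $\ell_x(e)\geq 1-\epsilon$ for every $e\in G$,
\item[(b)] $\ip xx_d\leq |x|$.
\end{enumerate}
Such a weighting nearly attains the capacity.

\begin{lemma}\label{lem:stable}
Let $x$ be $d$-stable and let $y$ be any weighting of $G$. Then
\begin{align*}
\ip xx_d\leq |x|\leq n,\qquad \ip xy_d\geq (1-\epsilon)|y|\qquad\text{and}\qquad F_d(x)\geq \capa_d(G)-4\epsilon n.
\end{align*}
\end{lemma}

\begin{proof}
The first statement follows from (b) and (\ref{eq:cs}). The load $\ell_x$ is monotone under inclusion, so (a) holds for every dependent set, which gives the second statement. Using it together with (b), we get
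\begin{align*}
F_d(y)-F_d(x)=2\big(|y|-\ip xy_d\big)+2\big(\ip xx_d-|x|\big)-\ip{y-x}{y-x}_d\leq 2\epsilon|y|.
\end{align*}
Only weightings with $F_d(y)\geq 0$ matter for the supremum, and these have $|y|\leq 2n$ by (\ref{eq:cs}).
\end{proof}

To compute a stable weighting we average the iterates of a multiplicative update known from nonnegative least squares \cite{DM,LeS}.

\begin{proposition}\label{prop:solver}
For every scale $d$, a $d$-stable weighting of $G$ can be found in time $O(k^{23})$.
\end{proposition}

\begin{proof}
For $e,f\in G$ let $K(e,f)=\sum_{\emptyset\neq S\subseteq e\cap f}d^{|S|-1}$. Then $0\leq K(e,f)\leq K(f,f)$, and $\ell_y(e)=\sum_{f\in G}K(e,f)y(f)$ whenever $y$ is supported on $G$.

Set $T=4k/\epsilon$. We define positive functions $y_1,\ldots,y_{T+1}$ on $G$. Let $y_1(e)$ be the power of two with $2^{-k-1}<K(e,e)y_1(e)\leq 2^{-k}$. Given $y_t$, obtain $y_{t+1}(e)$ by rounding $y_t(e)/\ell_{y_t}(e)$ down to $O(\log k)$ significant binary digits, in such a way that
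\begin{align}\label{eq:update}
\left(1-\frac\epsilon2\right)\frac{y_t(e)}{\ell_{y_t}(e)}\leq y_{t+1}(e)\leq \frac{y_t(e)}{\ell_{y_t}(e)}.
\end{align}
Since $\ell_{y_t}(e)\geq K(e,e)y_t(e)$, we have $y_t(e)\leq 1/K(e,e)$ for all $t$. Thus all loads are at most $2^k$, and one step divides a weight by at most $2^{k+1}$. Hence the numbers have $k^{O(1)}$ bits, and the $T$ steps take time $O(kT)=O(k^{23})$. We claim that $x=\frac1T\sum_{t=1}^Ty_t$ is $d$-stable.

By the inequality of arithmetic and geometric means and (\ref{eq:update}),
\begin{align*}
\ell_x(e)\geq \left(\prod_{t=1}^T\ell_{y_t}(e)\right)^{1/T}\geq \left(1-\frac\epsilon2\right)\left(\frac{y_1(e)}{y_{T+1}(e)}\right)^{1/T}\geq \left(1-\frac\epsilon2\right)2^{-(k+1)/T}\geq 1-\epsilon,
\end{align*}
which is (a). By convexity it is enough to check (b) for each $y_t$. It holds for $y_1$, because $\ell_{y_1}(e)\leq 1$ for every $e\in G$. For the others, put $a_e=y_{t+1}(e)/y_t(e)\leq 1/\ell_{y_t}(e)$. As $K$ is symmetric and $2a_ea_f\leq a_e^2+a_f^2$, we obtain
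\begin{align*}
\ip{y_{t+1}}{y_{t+1}}_d=\sum_{e,f\in G}K(e,f)y_t(e)y_t(f)a_ea_f\leq \sum_{e\in G}a_e^2\,y_t(e)\,\ell_{y_t}(e)\leq |y_{t+1}|.
\end{align*}
\end{proof}

We will only be able to sample vertices of weighted degree below $\theta$, and the gain from sampling a vertex will be proportional to the square of its degree. The next proposition provides a scale at which sampling is worthwhile.

\begin{proposition}\label{prop:scale}
Let $R\subseteq V$ be a set with $|R|\geq n/2$ such that $\{v\}\notin G$ for all $v\in R$. For $0\leq i\leq L$, let $x_i$ be a $d_i$-stable weighting of $G$ and let $U_i=\{v\in R:\: \deg_{x_i}(v)<\theta\}$. Then at least one of the following holds:
\begin{enumerate}
\item[i)] $|U_0|\geq n/4$.
\item[ii)] $\sum_{v\in U_i}\deg_{x_i}(v)^2\geq \sigma n$ for some $1\leq i\leq L$.
\end{enumerate}
\end{proposition}

The proof rests on the fact that the degrees change slowly from one scale to the next.

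\begin{lemma}\label{lem:slow}
For $x_0,\ldots,x_L$ as above,
\begin{align*}
\sum_{i=1}^L\sum_{v\in V}\left(\deg_{x_{i-1}}(v)-\deg_{x_i}(v)\right)^2\leq 2\gamma n.
\end{align*}
\end{lemma}

\begin{proof}
Fix $i$ and write $d=d_{i-1}$, $d'=d_i$, $x=x_{i-1}$, $y=x_i$ and $h=x-y$. The form $D(\cdot,\cdot)=\ip\cdot\cdot_{d'}-\ip\cdot\cdot_d$ is positive semidefinite. Since $h$ is supported on sets of size at most $k$ and $(d'/d)^k\leq 1+\gamma$, we have $D(h,h)\leq \gamma\ip hh_d$. Lemma \ref{lem:stable} gives
\begin{align*}
\ip{x}{x-y}_d\leq |x|-(1-\epsilon)|y|\qquad\text{and}\qquad \ip{y}{y-x}_{d'}\leq |y|-(1-\epsilon)|x|.
\end{align*}
The left-hand sides add up to $\ip hh_d-D(y,h)$, and the right-hand sides to at most $2\epsilon n$. Moreover,
\begin{align*}
D(y,h)\leq \frac{D(h,h)}{2\gamma}+\frac{\gamma D(y,y)}{2}\leq \frac{\ip hh_d}{2}+\frac{\gamma D(y,y)}{2}.
\end{align*}
Therefore $\ip hh_d\leq \gamma D(y,y)+4\epsilon n$. By Lemma \ref{lem:stable} again,
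\begin{align*}
D(y,y)=F_d(y)-F_{d'}(y)\leq \capa_d(G)-\capa_{d'}(G)+4\epsilon n,
\end{align*}
and consequently
\begin{align*}
\sum_{v\in V}\deg_h(v)^2\leq \ip hh_d\leq \gamma\left(\capa_{d_{i-1}}(G)-\capa_{d_i}(G)\right)+8\epsilon n.
\end{align*}
The sum over $i$ telescopes. By (\ref{eq:cs}) it is at most $\gamma n+8L\epsilon n\leq 2\gamma n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:scale}]
We first show that $U_L=R$. An edge $e$ containing a vertex $v\in R$ has size at least $2$, so $d_L\,x_L(e)^2\leq \ip{x_L}{x_L}_{d_L}\leq n$. Hence $\deg_{x_L}(v)\leq 2^k\sqrt{n/d_L}\leq 2^{-2k}<\theta$.

Suppose that i) fails, so that $|R\setminus U_0|\geq n/4$. For $v\in R\setminus U_0$, let $i\geq 1$ be the first index with $v\in U_i$. Then
\begin{align*}
\theta^2\leq \deg_{x_{i-1}}(v)^2\leq 2\deg_{x_i}(v)^2+2\left(\deg_{x_{i-1}}(v)-\deg_{x_i}(v)\right)^2.
\end{align*}
Summing over these vertices and applying Lemma \ref{lem:slow}, we obtain
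\begin{align*}
\sum_{i=1}^L\sum_{v\in U_i}\deg_{x_i}(v)^2\geq \frac{\theta^2n}{8}-2\gamma n=\frac{\theta^2n}{16}=L\sigma n,
\end{align*}
which implies ii).
\end{proof}

\section{Sampling and Cleaning for Theorem \ref{th:half}}\label{sec:cleaning}

We now show that each outcome of Proposition \ref{prop:scale} leads to progress.

\begin{proposition}\label{prop:round}
Let $d$ be a scale, let $x$ be the $d$-stable weighting of $G$ from Proposition \ref{prop:solver}, and let $U$ be a set of vertices with $\deg_x(v)<\theta$ for all $v\in U$.
\begin{enumerate}
\item[i)] If $d=1$ and $|U|\geq n/4$, then there is an independent set $J\subseteq U$ with $|J|\geq \epsilon n$.
\item[ii)] If $\sum_{v\in U}\deg_x(v)^2\geq \sigma n$, then there is an independent set $J\subseteq U$ with
\begin{align*}
\capa_d(G_J)\geq \capa_d(G)+\epsilon n.
\end{align*}
\end{enumerate}
In both cases $J$ can be found from $x$ and $U$ in time $O(k^3)$.
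\end{proposition}

We will analyse a random sample and then replace it by a member of a short explicit list. The list comes from the small-bias spaces of \cite{NN,AGHP}; a proof is included in Section \ref{sec:appendix}.

\begin{lemma}\label{lem:bias}
Let $1\leq b\leq s$ be integers and $p=2^{-b}$. In time $O(s^3)$ and with $2^{O(s)}$ processors one can construct sets $W_\omega\subseteq [2^s]$, indexed by $\omega\in\{0,1\}^{8s}$, such that for a uniformly random $\omega$ and every $S\subseteq[2^s]$,
\begin{align*}
\left|\PP(S\subseteq W_\omega)-p^{|S|}\right|\leq 2^{-2s}.
\end{align*}
\end{lemma}

We use the lemma in the following way. Let $U\subseteq V\subseteq[2^k]$, let $p=2^{-b}$ with $1\leq b=O(k)$, and let $U_p$ contain each vertex of $U$ independently with probability $p$. Call a function $Q$ on the subsets of $U$ \textit{short} if it is given as $Q(W)=\sum_{S\subseteq W}c_S$ with $2^{O(k)}$ nonzero coefficients and $\sum_S|c_S|\leq 2^{O(k)}$. For a large enough $s=O(k)$, the average of $Q(W_\omega\cap U)$ differs from $\EE Q(U_p)$ by at most $\epsilon$. Trying all $\omega$ in parallel, we find in time $O(k^3)$ a set $W\subseteq U$ with
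\begin{align}\label{eq:derand}
Q(W)\geq \EE Q(U_p)-\epsilon.
\end{align}

\begin{proof}[Proof of Proposition \ref{prop:round}]
Let $p$ be the power of two with $\rho/2<pd\leq \rho$. Following the idea of \cite{RS}, we introduce an auxiliary hypergraph of tuples of large degree, namely
\begin{align*}
\cA=\left\{\emptyset\neq S\subseteq V:\: d^{|S|-1}\deg_x(S)\geq \theta^{|S|}\right\}.
\end{align*}
Each member of $\cA$ lies in an edge of $G$, so $|\cA|\leq 2^{2k}$ and $\cA$ can be listed in time $O(k)$. For $W\subseteq U$, let $a(W)$ be the number of members of $\cA$ contained in $W$.

\begin{lemma}\label{lem:auxiliary}
Every edge of $G$ contains a member of $\cA$. Moreover,
\begin{align*}
\EE\, a(U_p)\leq \frac{p\sigma n}{4\theta^2}.
\end{align*}
\end{lemma}

\begin{proof}
An edge $e$ containing no member of $\cA$ would satisfy
\begin{align*}
\ell_x(e)\leq \sum_{\emptyset\neq S\subseteq e}\theta^{|S|}\leq (1+\theta)^k-1\leq \exp(1/2)-1<1-\epsilon,
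\end{align*}
contrary to (a). Next, let $S\in\cA$ be a subset of $U$ of size $j$. The assumption on $U$ forces $j\geq 2$. Since $pd\leq \sigma\theta^2/4$, we have
\begin{align*}
p^j=p\,(pd)^{j-1}d^{1-j}\leq \frac{p\sigma}{4\theta^2}\,\theta^{2j}d^{1-j}\leq \frac{p\sigma}{4\theta^2}\,d^{j-1}\deg_x(S)^2.
\end{align*}
It remains to sum over $S$ and recall that $\ip xx_d\leq n$.
\end{proof}

\begin{center}
\textbf{\underline{Cleaning Rule}}
\end{center}

Given $W\subseteq U$, simultaneously delete the smallest vertex of every member of $\cA$ contained in $W$. Let $J$ be the set of remaining vertices.

\medskip

The set $J$ contains no member of $\cA$, so it is independent by Lemma \ref{lem:auxiliary}. Also $|W\setminus J|\leq a(W)$. We choose $W$ separately for the two parts of the proposition.

\medskip
\noindent\underline{Case 1:} $d=1$ and $|U|\geq n/4$.

The function $Q(W)=|W|-a(W)$ is short and $|J|\geq Q(W)$. By Lemma \ref{lem:auxiliary},
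\begin{align*}
\EE Q(U_p)\geq \frac{pn}{4}-\frac{p\sigma n}{4\theta^2}\geq \frac{pn}{8}\geq \frac{\rho n}{16}\geq 8\epsilon n.
\end{align*}
Hence the set $W$ given by (\ref{eq:derand}) yields $|J|\geq \epsilon n$.

\medskip
\noindent\underline{Case 2:} $\sum_{v\in U}\deg_x(v)^2\geq \sigma n$.

For any $W\subseteq U$ and the corresponding $J$, let
\begin{align*}
z=\sum_{v\in J}\ \sum_{e\ni v}x(e)\,\mathbf{1}_{e\setminus\{v\}},
\end{align*}
where $\mathbf{1}_f$ gives weight $1$ to the set $f$ and weight $0$ to all other sets. For $e\in G$ and $v\in J$, the set $e\setminus\{v\}$ contains the edge $e\setminus J$ of $G_J$. Thus, with $\lambda=\sigma d/(4k)$, the function $x+\lambda z$ is a weighting of $G_J$, and
\begin{align}\label{eq:expand}
\capa_d(G_J)\geq F_d(x+\lambda z)=F_d(x)+2\lambda\big(|z|-\ip xz_d\big)-\lambda^2\ip zz_d.
\end{align}
We bound the last two terms by functions of $W$.

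For the linear term, set
\begin{align*}
g(v)=\sum_{e\ni v}x(e)\big(\ell_x(e)-1+\epsilon\big).
\end{align*}
By (a) all summands are nonnegative, and so by (b)
\begin{align*}
\sum_{v\in V}g(v)\leq k\big(\ip xx_d-(1-\epsilon)|x|\big)\leq k\epsilon n\leq \frac{\sigma n}{4}.
\end{align*}
The key observation is that removing a vertex $v$ from an edge $e$ lowers its load by at least the term $S=\{v\}$, that is, $\ell_x(e\setminus\{v\})\leq \ell_x(e)-\deg_x(v)$. Hence
\begin{align*}
|z|-\ip xz_d=\sum_{v\in J}\sum_{e\ni v}x(e)\big(1-\ell_x(e\setminus\{v\})\big)\geq \sum_{v\in J}\left(\deg_x(v)^2-g(v)\right).
\end{align*}
Each of the at most $a(W)$ deleted vertices has $\deg_x(v)^2-g(v)\leq\theta^2$. Therefore
\begin{align}\label{eq:A}
|z|-\ip xz_d\geq A(W):=\sum_{v\in W}\left(\deg_x(v)^2-g(v)\right)-\theta^2a(W),
\end{align}
and Lemma \ref{lem:auxiliary} gives
\begin{align}\label{eq:EA}
\EE A(U_p)\geq p\sigma n-\frac{p\sigma n}{4}-\frac{p\sigma n}{4}=\frac{p\sigma n}{2}.
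\end{align}

For the quadratic term, note that $\deg_z(S)=\sum_{v\in J\setminus S}\deg_x(S\cup\{v\})$. Since $J\subseteq W$,
\begin{align}\label{eq:B}
\ip zz_d\leq B(W):=\sum_{S\neq\emptyset}d^{|S|-1}\Bigg(\sum_{v\in W\setminus S}\deg_x(S\cup\{v\})\Bigg)^2.
\end{align}
The rank of $G$ is at most $k$, so $\sum_{v\notin S}\deg_x(S\cup\{v\})\leq k\deg_x(S)$, and a set of positive degree can be written as $S\cup\{v\}$ with $v\notin S$ in at most $k$ ways. Expanding the square and using $pdk\leq 1$, we obtain
\begin{align}
\EE B(U_p)&\leq \sum_{S\neq\emptyset}d^{|S|-1}\Bigg(p\sum_{v\notin S}\deg_x(S\cup\{v\})^2+p^2k^2\deg_x(S)^2\Bigg)\nonumber\\
&\leq \left(\frac{pk}{d}+p^2k^2\right)\ip xx_d\leq \frac{2pkn}{d}.\label{eq:EB}
\end{align}

Now let $Q=2\lambda A-\lambda^2B$. Its terms correspond to vertices, pairs of vertices and members of $\cA$. The coefficients of $A$ have total absolute value at most $2n+|\cA|$, those of $B$ are nonnegative with sum $B(U)\leq k^2n$, and $\lambda\leq 2^{12k}$. Thus $Q$ is short. By (\ref{eq:EA}) and (\ref{eq:EB}),
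\begin{align*}
\EE Q(U_p)\geq \lambda pn\left(\sigma-\frac{2k\lambda}{d}\right)=\frac{pd\,\sigma^2n}{8k}\geq \frac{\rho\sigma^2n}{16k}=8\epsilon n.
\end{align*}
Choose $W$ as in (\ref{eq:derand}). Then (\ref{eq:expand}), (\ref{eq:A}), (\ref{eq:B}) and Lemma \ref{lem:stable} imply that
\begin{align*}
\capa_d(G_J)\geq F_d(x)+Q(W)\geq \capa_d(G)-4\epsilon n+7\epsilon n\geq \capa_d(G)+\epsilon n.
\end{align*}
\end{proof}

\section{Proofs of Theorems \ref{th:main} and \ref{th:half}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{th:half}]
We maintain an independent set $I$ of $H$, initially empty, and write $R$ for the set of vertices it does not decide. As long as $|R|>n/2$, we perform the following round on the $k$-small hypergraph $G=H_I$:
\begin{enumerate}
\item[1)] Compute $d_i$-stable weightings $x_i$ for all $0\leq i\leq L$ in parallel, using Proposition \ref{prop:solver}.
\item[2)] Compute the sets $U_i$ of Proposition \ref{prop:scale}. Take $i=0$ if outcome i) holds, and otherwise take an index $i$ as in outcome ii).
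\item[3)] Apply the corresponding part of Proposition \ref{prop:round} to $d_i$, $x_i$ and $U_i$, and replace $I$ by $I\cup J$.
\end{enumerate}
The new set is independent in $H$, since $J$ is independent in $H_I$. To count the rounds, consider
\begin{align*}
\Phi(I)=|I|+\sum_{i=1}^L\capa_{d_i}(H_I).
\end{align*}
By (\ref{eq:monotone}), no summand decreases during a round. The set $J\subseteq R$ is disjoint from $I$, so by Proposition \ref{prop:round} one summand increases by at least $\epsilon n$. On the other hand, $0\leq \Phi(I)\leq (L+1)n$ by (\ref{eq:cs}). Hence the algorithm stops after at most $(L+1)/\epsilon=O(k^{25})$ rounds, each of which takes time $O(k^{23})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $k$ be the least power of two with $2^k\geq 8(n+m)$. Suppose that $I$ is independent and that the set $R$ of undecided vertices is nonempty. We show how to extend $I$ so that at least $|R|/8$ further vertices are decided.

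In every edge of $H_I$ that lies in $R$ and has more than $k$ vertices, mark the subset formed by its $k$ smallest vertices. For $W\subseteq R$, let $Q(W)$ be $|W|$ minus the number of marked sets contained in $W$. This function is short, so (\ref{eq:derand}) with $p=1/2$ gives a set $W$ with
\begin{align*}
Q(W)\geq \frac{|R|}{2}-m2^{-k}-\epsilon\geq \frac{|R|}{2}-\frac14\geq \frac{|R|}{4}.
\end{align*}
Delete from $W$ the smallest vertex of every marked set it contains. The remaining set $V'$ has size at least $|R|/4$, and the edges of $H_I$ contained in $V'$ form a $k$-small hypergraph $H'$ on $V'$.

By Theorem \ref{th:half}, we can find an independent set $J$ of $H'$ that decides at least half of $V'$. Then $I\cup J$ is independent in $H$ and decides all these vertices. Starting from $I=\emptyset$ and repeating this step $O(\log n)$ times, we decide every vertex. The total time is $O(k^{49})$ and the number of processors is $2^{O(k)}=(n+m)^{O(1)}$.
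\end{proof}

\section{Distributed algorithms}\label{sec:congest}

Apart from taking a few sums over all vertices, the algorithm above is local. To compute these sums we use the network decomposition of Rozho\v{n} and Ghaffari, in its version for the square of the network.

\begin{theorem}[\cite{RG}]\label{th:decomposition}
Consider a network with at most $N$ nodes and identifiers of $O(\log N)$ bits. In $(\log N)^{O(1)}$ CONGEST rounds one can deterministically partition the nodes into clusters, colour the clusters with $O(\log N)$ colours, and assign to each cluster a rooted tree in the network containing it, so that the following holds. Distinct clusters of the same colour are at distance at least $3$, every tree has depth $(\log N)^{O(1)}$, and every link belongs to $(\log N)^{O(1)}$ trees.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th:congest}]
Take a power of two $k=O(\log N)$ such that $2^k\geq 8N$ and all identifiers lie in $[2^k]$. Apply Theorem \ref{th:decomposition} to the incidence graph and treat the colours one after another, starting from $I=\emptyset$. For every cluster $C$ of the current colour, run the algorithm of Theorem \ref{th:main}, with this $k$, on the hypergraph with vertex set $C\cap V$ formed by the edges of $H_I$ contained in $C$. Then add all the outputs to $I$. No edge of $H$ has vertices in two of these clusters, so the new set is independent, and it decides every vertex in them. After the last colour, $I$ is maximal.

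It remains to implement one run in $(\log N)^{O(1)}$ rounds. Every edge $e$ of the current $k$-small hypergraph is handled by the node of an edge of $H$ from which it arises. This node sends the list of vertices of $e$ to each of them; if several nodes send the same list, the smallest vertex of $e$ selects one. Marked sets are handled in the same way. Thereafter the node keeps the vertices of $e$ informed of the weights and loads of $e$, and of which of them belong to the sets $R$, $U_i$ and $J$. Each update has $k^{O(1)}$ bits, and an edge node takes part in at most one run at a time.

A vertex $v$ therefore knows $\deg_x(S)$ for every current weighting $x$ and every $S\ni v$. In the sums defining $\ell_x(e)$, $a(W)$, $A(W)$, $B(W)$ and the number of marked sets in $W$, assign the term indexed by a vertex to that vertex, and the term indexed by a set to its smallest vertex. An edge obtains its load by adding the shares of its vertices, which implements Proposition \ref{prop:solver}. The stopping conditions and the choice of the scale depend only on sums over the vertices of $C$. These are computed and announced along the tree of $C$.

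Finally, consider the choice of $W$ in (\ref{eq:derand}). Whether $u\in W_\omega$ depends only on $\omega$ and the identifier of $u$, so each vertex can evaluate its share of $Q(W_\omega\cap U)$ for every $\omega$. We fix the $O(k)$ bits of $\omega$ one at a time by the method of conditional expectations. For each bit, the root collects the two conditional averages of $Q$ and announces the value with the larger one. Once $\omega$ is fixed, each vertex can tell whether it is deleted from $W$. A run thus consists of $k^{O(1)}$ steps, each taking $(\log N)^{O(1)}$ rounds.
\end{proof}

\section{Concluding Remarks}

\subsection{Other algorithms and models}

Our algorithm reads the edges in order to compute the weights. Some access of this kind is necessary: with only an independence oracle and polynomially many queries per round, $n^{\Omega(1)}$ rounds are needed \cite{KUW}. Beame and Luby \cite{BL} conjectured that a particular randomized algorithm, based on random permutations, runs in polylogarithmic time. Our argument does not analyse that algorithm.

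\subsection{The number of processors}

The polynomial number of processors in Theorem \ref{th:main} comes from handling all pairs of edges, all subsets of edges and all the sets $W_\omega$. The exponent of the running time can very likely be lowered with more care. Bringing the total work close to that of the sequential greedy algorithm seems to require a further idea, but we expect it to be possible.

\begin{conjecture}
Let $M=n+\sum_{e\in H}|e|$. A maximal independent set of $H$ can be found deterministically in time $(\log M)^{O(1)}$ with $O(M)$ processors.
\end{conjecture}

\section{Appendix}\label{sec:appendix}

\begin{proof}[Proof of Lemma \ref{lem:bias}]
We use the powering construction of \cite{AGHP}. Identify the field $\FF$ of order $2^{4s}$ with $\FF_2^{4s}$, and regard $\omega$ as a pair $(\alpha,\beta)\in\FF^2$. For $1\leq j\leq b2^s$, let $\xi_j\in\FF_2$ be the standard inner product of the vectors $\alpha^j$ and $\beta$. Split these bits into $2^s$ blocks of length $b$, one for each $v\in[2^s]$, and let $W_\omega$ consist of those $v$ whose block is zero.

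For a nonempty set $X$ of indices, the sum $\sum_{j\in X}\xi_j$ is the inner product of $\sum_{j\in X}\alpha^j$ and $\beta$. For fixed $\alpha$ it is a uniform bit, unless $\alpha$ is one of the at most $b2^s\leq 2^{2s}$ roots of the polynomial $\sum_{j\in X}t^j$. Hence $\big|\EE(-1)^{\sum_{j\in X}\xi_j}\big|\leq 2^{-2s}$. If $Y$ is the set of the $b|S|$ indices in the blocks of $S$, then
\begin{align*}
\PP(S\subseteq W_\omega)=2^{-|Y|}\sum_{X\subseteq Y}\EE(-1)^{\sum_{j\in X}\xi_j}.
\end{align*}
The term $X=\emptyset$ contributes $p^{|S|}$, and the other terms contribute at most $2^{-2s}$ in absolute value.

To construct $\FF$, form in parallel all products of two binary polynomials of degree less than $4s$, and take the first polynomial of degree $4s$ that does not occur. Each bit $\xi_j$, for each $\omega$, is then computed by a separate processor by repeated squaring, in time $O(s^3)$.
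\end{proof}

\end{document}
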